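# A compactness proof of Kihara's decomposition theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kihara used the Shore–Slaman join theorem to decompose a function whose $\mathbf\Sigma^0_{\alpha+1}$ preimages are uniformly $\mathbf\Sigma^0_{\beta+1}$. We give a short direct proof from compactness and the Borel hierarchy theorem, with no computability theory or dimension theory. The same proof gives pieces of optimal complexity at all levels, for all separable metrizable spaces. With Louveau's separation theorem, it also yields the Decomposability Conjecture.

## 1. Introduction

All spaces are separable and metrizable, all ordinals are countable, and $\mathcal N=\omega^\omega$. We write $\Sigma_\mu,\Pi_\mu,\Delta_\mu$ for the boldface Borel classes in their standard indexing [Ke, §22]. The $\Sigma_\mu$ set with code $c\in\mathcal N$ is $B^\mu_c$; the usual coding is recalled in §2.

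**Theorem 1.** *Let $f:X\to Y$ and $1+\eta\le\nu$. The following are equivalent.*

- **(a)** *There is a continuous $u:\mathcal N\to\mathcal N$ with $f^{-1}(B^{1+\eta}_c)=B^\nu_{u(c)}$ for all $c$.*
- **(b)** *There is a Borel $u$ with this property.*
- **(c)** *There is a countable partition of $X$ into $\Delta_\nu$ sets $X_n$ such that each $f|X_n$ is $\Sigma_{\mu_n}$-measurable for some $\mu_n\ge1$ with $\mu_n+\eta\le\nu$.*

**Corollary 2.** *If $X$ is analytic, these conditions are equivalent to $f^{-1}\Sigma_{1+\eta}\subseteq\Sigma_\nu$, with no uniformity assumed.*

### Previous results

Kihara writes $f\in\mathbf\Sigma^\to_{1+\eta,\nu}$ for (a). Given $\alpha\le\beta$, call a function *good* if it is $\Sigma_{\gamma+1}$-measurable for some $\gamma$ with $\gamma+\alpha\le\beta$. His main theorem [Ki, Theorems 1.4 and 1.5] makes three assertions, for Polish spaces having small transfinite inductive dimension.

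- **(K1)** If $f$ is good on each piece of a countable $\Delta_{\beta+1}$ partition, then $f\in\mathbf\Sigma^\to_{\alpha+1,\beta+1}$.
- **(K2)** If $f\in\mathbf\Sigma^\to_{\alpha+1,\beta+1}$, then $f$ is good on each piece of some countable partition.
- **(K3)** If $\beta<\alpha\cdot2$, the pieces in (K2) can be taken to be $\Delta_{\beta+1}$.

His proof translates the problem into iterated Turing jumps and applies the Shore–Slaman join theorem [SS], relativized to every countable ordinal. It also uses Kuratowski's extension theorem, the computable Jayne–Rogers theorem [PB], and Borel isomorphisms supplied by dimension theory.

Gregoriades, Kihara and Ng [GKN] removed the uniformity and dimension assumptions for analytic domains. At finite levels they obtain (c) with $\Delta_{\nu+1}$ pieces, and with $\Delta_\nu$ pieces under extra hypotheses. They also prove a transfinite version. They use Louveau's theorem and extend the join theorem to the continuous degrees.

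For finite $\nu$, Corollary 2 is the Decomposability Conjecture. The case $\nu=2$ is the Jayne–Rogers theorem [JR]. The case $\nu=3$ is due to Semmes [Se] on $\mathcal N$, and to Ding, Kihara, Semmes and Zhao [DKSZ] on Polish spaces. Further cases were derived from Solecki's dichotomy in [MR, PS]. Day and Marks have announced a proof of the conjecture under an additional determinacy hypothesis; I have not seen a written account.

### What is new

The main contribution is the proof of Theorem 1 in §§2–5. Beyond elementary properties of Borel classes, it quotes two textbook facts: every separable metrizable space embeds in the Hilbert cube, and $\Sigma_\mu\ne\Pi_\mu$ on $2^\omega$ [Ke, 4.14 and 22.4].

The partial order we use is a stripped-down form of the Kumabe–Slaman forcing of [SS]. The use of compactness on its finite side conditions, and the alternation of deciding and coding in Step 2, also come from there.

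The simplification is to *read the pieces of $f$ directly off the forcing relation*. We neither use nor reprove the join theorem. Nothing has to be effective, so there are no Turing functionals, basis theorems or ordinal notations. One argument handles all spaces and both successor and limit levels.

The result is also stronger, since the restriction $\beta<\alpha\cdot 2$ disappears. To my knowledge, Theorem 1 in this generality and the ZFC proof of Corollary 2 are new. Louveau's theorem is used only for Corollary 2.

**An indexing correction.** In the standard indexing, (K2) is false as printed when $\alpha$ is finite and $\beta+1=\lambda+\alpha$ for a limit $\lambda$. In that case $\Sigma_\lambda$-measurable pieces must also be allowed. Section 6 gives a counterexample and proves the corrected statement. It derives (K1), (K3) and every other case of (K2) exactly as stated.

## 2. Codes and the easy implications

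Identify $c\in\mathcal N$ with a sequence $((c)_n)_n\in\mathcal N^\omega$. In a space $Z$ with base $O_0=\emptyset,O_1,\dots$, put
$$B^1_c=\bigcup_nO_{c(n)},\qquad B^\mu_c=\bigcup_n\bigl(Z\setminus B^{\mu[n]}_{(c)_n}\bigr)\quad(\mu>1),$$
where $(\mu[n])_n$ lists every ordinal in $[1,\mu)$ infinitely often. This coding has two standard properties.

- **(C1)** The set $\{(x,c):x\in B^\mu_c\}$ is $\Sigma_\mu$.
- **(C2)** For each $S\in\Sigma_\mu(Z\times\mathcal N)$ there is a continuous $c:\mathcal N\to\mathcal N$ with $(x,z)\in S\iff x\in B^\mu_{c(z)}$.

Both follow by induction on $\mu$. For (C2) with $\mu=1$, write $S=\bigcup_nO_{k_n}\times[\rho_n]$, and let $c(z)(n)$ be $k_n$ if $\rho_n\subset z$ and $0$ otherwise. For $\mu>1$, combine the maps for the terms of the union. Any other coding with these two properties would serve equally well.

The implication (a)⇒(b) is trivial.

Assume (c). On $X_n\times\mathcal N$, the map $f\times\mathrm{id}$ is $\Sigma_{\mu_n}$-measurable. By induction on $\zeta$, it pulls $\Sigma_{1+\zeta}$ sets back to relatively $\Sigma_{\mu_n+\zeta}$ sets. So by (C1) the set $\{(x,c):f(x)\in B^{1+\eta}_c\}$ is $\Sigma_\nu$, and (C2) gives (a).

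It remains to prove (b)⇒(c). If $\eta=0$, take the single piece $X$ with $\mu_0=\nu$. **Through §5, assume (b) and $\eta\ge1$.** In particular, $\nu\ge2$ and $f$ is $\Sigma_\nu$-measurable.

## 3. Formulas and forcing

We describe subsets of $X\times\mathcal N$ by *formulas*, defined inductively.

- Each $\rho\in\omega^{<\omega}$ is an *atomic* formula. It is true at $(x,z)$ if $\rho\subset z$.
- Given formulas $\varphi_j$ and open sets $U_j\subseteq X$ for $j\in\omega$, there is a *compound* formula $\varphi=\bigwedge_j\neg(U_j\wedge\varphi_j)$. Call $\varphi_j$ *active at $x$* if $x\in U_j$. Then $\varphi$ is true at $(x,z)$ if no active $\varphi_j$ is true there.

A formula has countably many subformulas, itself included. It is *pure* if every open set occurring in it, at any depth, is $X$. Every set $X\times B$ with $B$ Borel is defined by a pure formula. Pure formulas have *rank* $0$. For the others, put $\operatorname{rk}\varphi=\sup_j(\operatorname{rk}\varphi_j+1)$.

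**Lemma 3.** *For each $S\in\Sigma_{1+\eta}(Y\times\mathcal N)$ there are formulas $\theta_i$ $(i\in\omega)$ of rank $<\nu$ such that*
$$(f(x),z)\in S\iff\text{some }\theta_i\text{ is true at }(x,z).$$

*Proof.* By (C2) and (b), there is a Borel $v:\mathcal N\to\mathcal N$ such that the left side is equivalent to $x\in B^\nu_{v(z)}$. By (C1), it suffices to show that the preimage of any $\Pi_\mu$ set under $\mathrm{id}\times v$ is defined by a formula of rank $\le\mu$. For $\mu=1$, this preimage is the complement of a countable union of sets $U_j\times B_j$ with $U_j$ open and $B_j$ Borel. The inductive step is immediate, taking all $U_j=X$. ∎

The conclusion of Lemma 3 and the measurability of $f$ persist when $Y$ is enlarged, and (c) is unaffected. We use nothing else about $f$. So **from now on $Y$ is the Hilbert cube.**

List a base $(V_a)_{a\in\omega}$ of $Y$ so that $V_0=\emptyset$ and every member has both an even and an odd index. For finite strings $\sigma\subseteq\tau$, define the open set
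$$W(\sigma,\tau)=Y\setminus\bigcup_{|\sigma|\le n<|\tau|}\overline{V_{\tau(n)}}.$$

A *condition* is a pair $(\sigma,F)$ with $\sigma\in\omega^{<\omega}$ and $F\subseteq Y$ finite. Conditions are partially ordered by
$$(\tau,G)\le(\sigma,F)\iff\sigma\subseteq\tau,\quad F\subseteq G,\quad F\subseteq W(\sigma,\tau).$$
Thus a condition lists finitely many basic sets and promises that the closures of all later ones will miss $F$. We can always append $0$ to $\sigma$. Since $F$ is finite, we also have:

> **(E)** If $y\notin F$, there is an $a$ of any prescribed parity with $y\in V_a$ and $(\sigma^\frown a,F)\le(\sigma,F)$.

For $x\in X$, define $p\Vdash_x\varphi$, read "$p$ forces $\varphi$ at $x$", by recursion.

- For atomic $\rho$, $(\sigma,F)\Vdash_x\rho$ if $\rho\subseteq\sigma$.
- For compound $\varphi$, $p\Vdash_x\varphi$ if no $q\le p$ forces an active $\varphi_j$.

Forcing is preserved under extension, in particular under enlarging $F$. For pure formulas it does not depend on $x$.

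Fix $x$. A condition *settles* a compound $\varphi$ if it forces either $\varphi$ or some active $\varphi_j$. By the definition of forcing, every condition has an extension that settles $\varphi$.

Let $\Phi$ be a countable set of formulas closed under subformulas. A sequence $p_0\ge p_1\ge\cdots$ is *$\Phi$-generic at $x$* if the union of its strings is a point $z\in\mathcal N$, called its *limit*, and each compound member of $\Phi$ is settled by some $p_n$. Such a sequence can be started at any condition.

**Lemma 4.** *For such a sequence, $\varphi\in\Phi$ is true at $(x,z)$ if and only if some $p_n$ forces $\varphi$.*

*Proof.* Use induction on $\varphi$. The atomic case is clear. If some $p_n$ forces a compound $\varphi$, then no $p_m$ forces an active $\varphi_j$, since otherwise $p_{\max(m,n)}$ would. So all active $\varphi_j$ are false, and $\varphi$ is true. If no $p_n$ forces $\varphi$, then the condition settling $\varphi$ forces an active $\varphi_j$. This $\varphi_j$ is true, so $\varphi$ is false. ∎

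## 4. The pieces

**Lemma 5 (compactness).** *Let $\mu\ge1$ and $\operatorname{rk}\varphi\le\mu$. For each string $\sigma$ and closed $H\subseteq Y^k$, the set*
$$T(\sigma,\varphi,H)=\{x:(\sigma,\{y_1,\dots,y_k\})\Vdash_x\varphi\text{ for some }(y_1,\dots,y_k)\in H\}$$
*is $\Pi_\mu$.*

*Proof.* Use induction on $\mu$. If $\varphi$ is pure, the set is $\emptyset$ or $X$. Otherwise $\varphi$ is compound, and each $\varphi_j$ is pure or has rank in $[1,\mu)$. Hence the sets
$$E_{j,\tau}=U_j\cap\bigcup_lT(\tau,\varphi_j,Y^l)\qquad(j\in\omega,\ \tau\supseteq\sigma)$$
are $\Sigma_\mu$. If $(\tau,G)$ forces $\varphi_j$, so does $(\tau,G\cup F)$. Therefore
$$(\sigma,F)\nVdash_x\varphi\iff\text{for some }(j,\tau),\ \ x\in E_{j,\tau}\text{ and }F\subseteq W(\sigma,\tau).$$
So $x\notin T(\sigma,\varphi,H)$ exactly when the open sets $W(\sigma,\tau)^k$, for the pairs $(j,\tau)$ with $x\in E_{j,\tau}$, cover $H$. By compactness,
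$$X\setminus T(\sigma,\varphi,H)=\bigcup_I\ \bigcap_{(j,\tau)\in I}E_{j,\tau},$$
where $I$ ranges over the finite sets of pairs with $H\subseteq\bigcup_{(j,\tau)\in I}W(\sigma,\tau)^k$. This is a $\Sigma_\mu$ set. ∎

A *tag* is a tuple $t=(\sigma,\varphi,a,k)$ with $a,k\in\omega$. Each formula has countably many tags. Put
$$M_t(x)=\{y:(\sigma,\{y,y_1,\dots,y_k\})\Vdash_x\varphi\text{ for some }y_1,\dots,y_k\in Y\setminus V_a\},$$
$$D_t=\{x:M_t(x)=\{f(x)\}\}.$$

Say that $(\sigma,\varphi)$ *needs $y$ at $x$* if $(\sigma,F)\Vdash_x\varphi$ for some $F$, and every such $F$ contains $y$.

**Lemma 6.**

1. *Let $t=(\sigma,\varphi,a,k)$ and $\mu=\max(1,\operatorname{rk}\varphi)$. For every closed $L\subseteq Y$, the set $\{x:M_t(x)\cap L\ne\emptyset\}$ is $\Pi_\mu$. Hence $f|D_t$ is $\Sigma_\mu$-measurable.*
2. *If $(\sigma,\varphi)$ needs $y$ at $x$, then $M_t(x)\subseteq\{y\}$ for every tag $t=(\sigma,\varphi,a,k)$ with $y\in V_a$. Equality holds for at least one such tag.*

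*Proof.* (1) The set is $T(\sigma,\varphi,L\times(Y\setminus V_a)^k)$, and on $D_t$ it agrees with $f^{-1}(L)$.

(2) Suppose $(\sigma,\{y_0,\dots,y_k\})$ forces $\varphi$ and $y_1,\dots,y_k\notin V_a$. One of these points is $y$, and since $y\in V_a$ it must be $y_0$. For equality, take $F$ with $(\sigma,F)\Vdash_x\varphi$, choose $a$ with $V_a\cap F=\{y\}$, and let $k=|F|-1$. ∎

## 5. Proof of (b)⇒(c)

It suffices to *cover* $X$ by countably many $\Sigma_\nu$ sets on which $f$ has the required measurability. Indeed, each is a countable union of $\Delta_\nu$ sets, and these can be made disjoint.

We apply Lemma 3 twice. The first application controls the complexity of the pieces, and the second controls the complexity of $f$ on them.

### Step 1

*$X$ is covered by countably many $\Sigma_\nu$ sets $P$ such that $f|P$ is $\Sigma_\kappa$-measurable for some $\kappa<\nu$ depending on $P$.*

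Apply Lemma 3 to the closed set
$$S=\{(y,z):y\notin V_{z(n)}\text{ for all }n\}.$$
Let $\Phi$ consist of all subformulas of the resulting $\theta_i$. Fix $x$.

First, some condition forces some $\theta_i$. Indeed, a $\Phi$-generic sequence starting at $(\emptyset,\{f(x)\})$ has a limit $z$ with $(f(x),z)\in S$, and Lemma 4 applies.

Second, if $(\sigma,F)\Vdash_x\theta_i$, then $f(x)\in F$. Otherwise (E) gives an extension $(\sigma^\frown a,F)$ with $f(x)\in V_a$. Let $z$ be the limit of a $\Phi$-generic sequence starting there. Then $\theta_i$ is true at $(x,z)$ but $(f(x),z)\notin S$, a contradiction.

Thus $(\sigma,\theta_i)$ needs $f(x)$ whenever some $(\sigma,F)$ forces $\theta_i$, and this happens for at least one pair $(\sigma,i)$. By Lemma 6(2), the sets
$$P_t=\{x:f(x)\in V_a\text{ and }M_t(x)\ne\emptyset\},\qquad t=(\sigma,\theta_i,a,k),$$
cover $X$ and satisfy $P_t\subseteq D_t$. By Lemma 6(1) and the $\Sigma_\nu$-measurability of $f$, they are as required.

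This proves (c) when $\eta=1$.

### Step 2

*$X$ is covered by countably many sets $D_t$ whose formulas $\varphi$ satisfy $\max(1,\operatorname{rk}\varphi)+\eta\le\nu$.*

Let $\delta$ be least with $\delta+\eta>\nu$. Then $\delta\ge2$, and every formula of rank $<\delta$ satisfies the required inequality.

Let $R\subseteq Y\times\mathcal N$ consist of the pairs $(y,z)$ such that $y\in V_{z(n)}$ for infinitely many $n$, and $y$ lies on the boundary of no $V_{z(n)}$. For such a pair, let $h(y,z)\in2^\omega$ list, in order, the parities of the entries $z(n)$ with $y\in V_{z(n)}$. For each $n$, the truth value of $y\in V_{z(n)}$ is locally constant on $R$. So $h:R\to2^\omega$ is continuous.

Choose $A\subseteq2^\omega$ in $\Sigma_{1+\eta}\setminus\Pi_{1+\eta}$, and then $S\in\Sigma_{1+\eta}(Y\times\mathcal N)$ with $S\cap R=h^{-1}(A)$. Take formulas $\theta_i$ for this $S$ from Lemma 3. Let $\Phi=\{\psi_0,\psi_1,\dots\}$ be the set of their subformulas of rank $<\delta$. It is closed under subformulas.

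We show that the sets $D_t$ with formula in $\Phi$ cover $X$. Suppose $x$ lies in none of them, and put $y=f(x)$. By Lemma 6(2), no pair $(\tau,\psi)$ with $\psi\in\Phi$ needs $y$ at $x$. This lets us settle formulas without touching $y$:

> **(∗)** If $y\notin F$ and $\varphi\in\Phi$ is compound, then some $(\tau,G)\le(\sigma,F)$ settles $\varphi$ and satisfies $y\notin G$ and $y\in W(\sigma,\tau)$.

To see this, take $(\tau,G_0)\le(\sigma,F\cup\{y\})$ forcing $\psi$, where $\psi$ is $\varphi$ or an active $\varphi_j$. Since $(\tau,\psi)$ does not need $y$, some $(\tau,G_1)$ with $y\notin G_1$ also forces $\psi$. Then $G=G_1\cup F$ works.

For each $w\in2^\omega$, build conditions $p^w_0=(\emptyset,\emptyset)\ge p^w_1\ge\cdots$ whose finite sets omit $y$. Pass from $p^w_n$ to $p^w_{n+1}$ in two moves:

1. If $\psi_n$ is compound, settle it using (∗).
2. Using (E), append an index $a$ of parity $w(n)$ with $y\in V_a$.

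Make the choices so that $p^w_n$ depends only on $w|n$. The sequence is $\Phi$-generic at $x$; let $z_w$ be its limit.

The sets listed in the first move have closures missing $y$, while those listed in the second contain $y$. So $(y,z_w)\in R$ and $h(y,z_w)=w$. Writing $A_\varphi=\{w:\varphi\text{ is true at }(x,z_w)\}$, we obtain
$$A=\bigcup_iA_{\theta_i}.$$

We claim that every subformula $\varphi$ of a $\theta_i$ satisfies
$$\operatorname{rk}\varphi<\delta+\zeta\ \Longrightarrow\ A_\varphi\in\Sigma_{1+\zeta}.$$
Use induction on $\zeta$. If $\operatorname{rk}\varphi<\delta$, Lemma 4 gives $A_\varphi=\{w:\exists n\ p^w_n\Vdash_x\varphi\}$, which is open. Otherwise $\operatorname{rk}\varphi=\delta+\zeta'$ with $\zeta'<\zeta$, and every $A_{\varphi_j}$ is $\Sigma_{1+\zeta'}$ by induction. The set $A_\varphi$ is the complement of the union of the active ones, so it lies in $\Pi_{1+\zeta'}\subseteq\Sigma_{1+\zeta}$.

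Since $\nu<\delta+\eta$ and $\eta\ge1$, there is $\zeta<\eta$ with $\nu\le\delta+\zeta$. The claim gives $A\in\Sigma_{1+\zeta}\subseteq\Pi_{1+\eta}$, contradicting the choice of $A$.

### Step 3

Let $\eta\ge2$. We intersect the two covers. Take $P$ and $\kappa<\nu$ from Step 1, and $D_t$ from Step 2. Put $\mu=\max(1,\operatorname{rk}\varphi)$, where $\varphi$ is the formula of $t$. By Lemma 6(1), $f$ is $\Sigma_\mu$-measurable on $P\cap D_t$, and $\mu+\eta\le\nu$.

A point $x$ lies in $D_t$ exactly when $M_t(x)\neq\emptyset$ and there is no $b$ with
$$f(x)\in V_b\quad\text{and}\quad M_t(x)\cap(Y\setminus V_b)\ne\emptyset.$$
So by Lemma 6(1), $P\cap D_t$ is $\Pi_{\max(\kappa,\mu+1)}$ relative to $P$. Since $\eta\ge2$, we have $\mu+1<\nu$. Hence $P\cap D_t$ is $\Sigma_\nu$ in $X$. These sets form the required cover, and Theorem 1 is proved. ∎

## 6. Kihara's formulation

Let $\alpha\le\beta$. Put $\nu=\beta+1$ and define $\eta$ by $1+\eta=\alpha+1$. Thus $\eta=\alpha$ for finite $\alpha$, and $\eta=\alpha+1$ for infinite $\alpha$. Call $(\alpha,\beta)$ *exceptional* if $\alpha$ is finite and $\beta+1=\lambda+\alpha$ for a limit $\lambda$.

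For a successor $\mu=\gamma+1$, we have $\mu+\eta=\gamma+\alpha+1$. Therefore
$$\mu+\eta\le\nu\iff\gamma+\alpha\le\beta.$$
So (c)⇒(a) gives (K1), and every piece in (c) with a successor index is good.

Now let $\mu$ be a limit with $\mu+\eta\le\nu$. Then $\mu+\alpha\le\beta$, unless $\alpha$ is finite and $\mu+\alpha=\beta+1$. So a $\Sigma_\mu$-measurable function is good, with $\gamma=\mu$, unless the pair is exceptional and $\mu=\lambda$.

Hence (a)⇒(c) gives (K2), **with $\Delta_{\beta+1}$ pieces, for every non-exceptional pair**. This includes (K3), because if $\alpha$ is finite and $\beta<\alpha\cdot2$, then $\beta$ is finite. For an exceptional pair, it gives the same conclusion with $\Sigma_\lambda$-measurable pieces allowed.

**The correction is necessary.** Let $(\alpha,\beta)$ be exceptional. Define $f:\mathcal N\to2^\omega$ by
$$f(x)(n)=1\iff x\notin B^{\lambda[n]}_{(x)_n}.$$
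By (C1), $f$ is $\Sigma_\lambda$-measurable. So $f\in\mathbf\Sigma^\to_{\alpha+1,\beta+1}$ by (c)⇒(a).

Suppose $f$ were good on each set of a cover $(X_m)_{m\in\omega}$. The inequality $\gamma+\alpha\le\beta$ implies $\gamma+1<\lambda$. So there are distinct numbers $n_m$ such that $f|X_m$ is $\Sigma_{\lambda[n_m]}$-measurable. Choose codes $c_m$ with
$$f(x)(n_m)=1\iff x\in B^{\lambda[n_m]}_{c_m}\qquad(x\in X_m).$$
A point $x$ with $(x)_{n_m}=c_m$ for all $m$ then lies in no $X_m$, a contradiction.

The discrepancy is only one of indexing: the $\alpha$-th Turing jump corresponds to $\Sigma_{1+\alpha}$. If every Borel index $\xi+1$ in (K1)–(K3) is read as $1+\xi$, all three follow without exception from Theorem 1, with $\eta=\alpha$ and $\nu=1+\beta$.

## 7. Proof of Corollary 2

This section is not needed for Kihara's theorem. Following [GKN], we obtain (b) from the following result.

**Louveau's separation theorem** [Lo]. *Let $Z$ be Polish and let $A_0,A_1\subseteq Z\times\mathcal N$ be analytic. Suppose that for each $c\in\mathcal N$, some $\Sigma_\nu$ subset of $Z$ contains the section $A_0^c$ and misses $A_1^c$. Then there is a Borel $u:\mathcal N\to\mathcal N$ such that $B^\nu_{u(c)}$ does so for every $c$.*

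This is the standard parametrized form of the theorem. The effective form provides a separating set with a code that is $\Delta^1_1$ in $c$ and a fixed parameter, and $\Delta^1_1$ selection [Mo, §4D] then gives $u$.

Let $X$ be an analytic subset of a Polish space $Z$, and code subsets of $X$ using the trace of a base of $Z$. Suppose $f^{-1}\Sigma_{1+\eta}\subseteq\Sigma_\nu$. Then $f$ is Borel, so the sets
$$A_0=\{(x,c)\in X\times\mathcal N:f(x)\in B^{1+\eta}_c\},\qquad A_1=(X\times\mathcal N)\setminus A_0$$
are Borel in $X\times\mathcal N$, and hence analytic in $Z\times\mathcal N$. Each $A_0^c$ is the trace on $X$ of a $\Sigma_\nu$ subset of $Z$. Louveau's theorem therefore gives (b). Conversely, (b) trivially implies $f^{-1}\Sigma_{1+\eta}\subseteq\Sigma_\nu$. ∎

In particular, let $X$ be analytic and $1\le m\le n<\omega$. Then $f^{-1}\Sigma_m\subseteq\Sigma_n$ if and only if $f$ is $\Sigma_{n-m+1}$-measurable on each piece of a countable $\Delta_n$ partition of $X$.
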